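\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\tsp}{tsp}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Stochastic approximation and the compression of wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
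We compute the $L_p$-compression exponent of a wreath product from the exponents of its factors. If $G$ and $H$ are finitely generated groups, $G$ is non-trivial, $H$ is not virtually cyclic and $1\leq p\leq 2$, then
$\alpha_p^*(G\wr H)=\min\{\alpha_p^*(G),\alpha_p^*(H),1/p\}$,
and the same formula holds for the equivariant exponents. For $p=1$ no restriction on the groups is needed. In particular, the Hilbert compression exponent of $\bZ\wr(\bZ\wr\bZ)$ is $1/2$, and so is that of every non-abelian free solvable group of finite rank and derived length at least $3$, while all iterated wreath products of cyclic groups have $L_1$-compression exponent $1$. This answers questions of Arzhantseva, Guba and Sapir, of Sale, and of Li. The proof lifts a stochastic approximation of the base group to the wreath product, in such a way that the loss depends on the two configurations being compared and not on the growth of the base.
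\end{abstract}

\maketitle

\section{Introduction}

Compression exponents, introduced by Guentner and Kaminker \cite{GK04}, measure how well the large scale geometry of a finitely generated group can be reproduced in a Banach space. The $L_p$-compression exponent $\alpha_p^*(\Gamma)$ of a group $\Gamma$ is the supremum of those $\alpha\in[0,1]$ for which some Lipschitz map $\psi\colon\Gamma\to L_p$ satisfies $\norm{\psi(u)-\psi(v)}_p\gtrsim d_\Gamma(u,v)^\alpha$. Allowing only orbit maps of affine isometric actions gives the equivariant exponent $\alpha_p^\#(\Gamma)$. Wreath products have been the main test case for these invariants. Computing a distance in $G\wr H$ means solving a travelling salesman problem in the base group $H$, and exact values of the exponents have mostly been obtained for bases in which that problem is well understood.

Arzhantseva, Guba and Sapir \cite{AGS06} proved that $\alpha_2^*(\bZ\wr H)\leq 1/2$ when $H$ has superpolynomial growth, and they asked for the values of $\alpha_2^*(\bZ\wr\bZ)$ and $\alpha_2^*(\bZ\wr(\bZ\wr\bZ))$. The first is $2/3$ by \cite{ANP09} and \cite{NP08}, and equivariant exponents over the base $\bZ$ were determined by Brieussel and Zheng \cite{BZ21}. Naor and Peres \cite{NP11} dealt with bases of polynomial growth. Free bases were treated by Cornulier, Stalder and Valette \cite{CSV12}, and hyperbolic median graphs by Genevois \cite{Gen}. For a general base, the best estimate that we know of is Li's inequality \cite[Theorem 1.1]{Li10}
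\begin{equation}\label{eq:Li}
\alpha_p^*(G\wr H)\geq\max\Big\{\frac1p,\frac12\Big\}\cdot\min\Big\{\alpha_1^*(G),\frac{\alpha_1^*(H)}{1+\alpha_1^*(H)}\Big\}
\end{equation}
(see \cite{Gen} for a related bound for graphs). It places $\alpha_2^*(\bZ\wr(\bZ\wr\bZ))$ between $1/4$ and $1/2$, and it deteriorates under iteration. For the groups $W_1=\bZ\wr\bZ$, $W_{k+1}=\bZ\wr W_k$ it gives $\alpha_1^*(W_k)\geq1/k$, and Li asked whether $\inf_k\alpha_1^*(W_k)>0$ \cite[Remark 1.1]{Li10}. Sale \cite{Sale15} deduced from \eqref{eq:Li} that a free solvable group of derived length $d$ has Hilbert compression exponent at least $1/(2d-2)$, and asked whether this exponent is ever smaller than $1/2$.

In this paper we show that there is no deterioration. For every $p\in[1,2]$, every non-trivial $G$ and every $H$ that is not virtually cyclic,
\[
\alpha_p^*(G\wr H)=\min\Big\{\alpha_p^*(G),\alpha_p^*(H),\frac1p\Big\}
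\qquad\text{and}\qquad
\alpha_p^\#(G\wr H)=\min\Big\{\alpha_p^\#(G),\alpha_p^\#(H),\frac1p\Big\}.
\]
The three questions left open above are answered as special cases. The formulas come from a finer statement: if $G$ and $H$ have embeddings into $L_p$ with compression function $\rho$, and $\rho^p$ is subadditive, then $G\wr H$ has one with compression function of order $\rho/\log^4\rho$.

The starting point is an idea of Baudier, Motakis, Schlumprecht and Zs\'ak \cite{BMSZ20}. Instead of solving the travelling salesman problem in the base, they replace the base by a random dominating tree, lift this approximation to the lamplighter space, and average. Together with \cite{FRT04}, this embeds the lamplighter space over any $n$-point metric space into $L_1$ with distortion $O(\log n)$. For a ball of radius $t$ in a group of exponential growth the bound is $O(t)$, which says nothing about compression. However, two elements of $G\wr H$ at distance $t$ differ in at most $t$ lamps. A lower bound for this pair only needs the random approximation to separate those $t$ sites, with good probability. If $H$ is mapped into $L_p$, this can be arranged at a cost polynomial in $\log t$, by a distribution that does not depend on the sites. To reach $p>1$, we replace the subtrees of a random tree by random cells with soft boundaries, which we pull back from a torus of dimension $O(\log t)$.

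Several ingredients have precedents. Recording the lamps on the far side of a wall is the construction of \cite{CSV12}, also used in \cite{Li10}, and it appears with smooth cut-offs around balls in \cite{NP11}. Our lifting lemma is a common form of these constructions and of the one in \cite{BMSZ20}. Separating points by independent stable projections is a standard hashing technique \cite{DIIM04}. The principle that the loss should depend on the size of the sets being compared was used for the earthmover distance by Andoni, Indyk and Krauthgamer \cite{AIK08}.

In Section \ref{sec:metrics} we reduce the problem to an estimate on separated sets, and in Section \ref{sec:lifting} we prove the lifting lemma. The random cells are constructed in Section \ref{sec:cells}. The formulas, their consequences and the limits of the method are discussed in Section \ref{sec:app}. Section \ref{sec:trees} returns to random trees, which give a smaller logarithmic loss in $L_1$.

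\section{Wreath product metrics and travelling salesman tours}\label{sec:metrics}

Throughout, $G$ and $H$ are finitely generated groups with left-invariant word metrics $d_G$ and $d_H$. Identity elements are denoted by $e$, and two elements are \emph{adjacent} if their distance is $1$. Let $G^{(H)}$ be the group of finitely supported functions $f\colon H\to G$. The group $H$ acts on functions on $H$ by $(hf)(z)=f(h^{-1}z)$. The \emph{wreath product} $\Gamma=G\wr H$ is the set $G^{(H)}\times H$ with the product $(g,h)(f,x)=(g\cdot hf,hx)$. For its standard generators, a neighbour of $(f,x)$ is obtained either by moving $x$ to an adjacent point of $H$, or by moving $f(x)$ to an adjacent point of $G$. For two elements of $\Gamma$ we will always write
\[
u=(f,x),\qquad v=(g,y),\qquad S=\{z\in H:\ f(z)\neq g(z)\}.
\]
The word metric of $\Gamma$ is then given by
\begin{equation}\label{eq:distance}
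d_\Gamma(u,v)=\tsp(x,S,y)+\sum_{z\in S}d_G(f(z),g(z)),
\end{equation}
where $\tsp(x,S,y)$ is the length of a shortest walk in $H$ from $x$ to $y$ that visits every point of $S$ (see \cite[Section 2]{NP11}).

By $L_p$ we mean any separable real $L_p$-space. A map from a group into $L_p$ is \emph{equivariant} if it is an orbit map of an action by affine isometries. The choice of the measure space is immaterial, since multiplying it by $[0,1]$ gives a space isometric to $L_p[0,1]$, to which the action extends. With our convention that $\alpha\leq1$, finite groups have all their exponents equal to $1$. Logarithms are natural, and the constants implicit in $\lesssim$ and $\gtrsim$ may depend on the groups and the maps, but not on the points.

\begin{defn}
A \emph{$p$-gauge} is a non-decreasing function $\rho\colon[0,\infty)\to[0,\infty)$ such that $\rho(0)=0$, $\rho(1)=1$ and $\rho^p$ is subadditive. For any function $\rho$, a \emph{$\rho$-embedding} of a group into $L_p$ is a Lipschitz map $\psi$ such that $\norm{\psi(a)-\psi(b)}_p\geq\rho(d(a,b))$ for all $a,b$.
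\end{defn}

For example, $t\mapsto t^\alpha$ is a $p$-gauge when $0<\alpha\leq1/p$. A constant factor in the lower bound can be removed by rescaling, which preserves equivariance. Our losses will be measured by the functions
\[
\theta_\kappa(s)=\frac{s}{\log^\kappa(60+s)},\qquad 0<\kappa\leq4.
\]
Since $\log60>4$, each $\theta_\kappa$ is increasing. Moreover $\theta_\kappa(s)\leq s$, and $\theta_\kappa(s/c)\geq\theta_\kappa(s)/c$ for $c\geq1$.

The first lemma says that only the closed tour through $S$ requires attention.

\begin{lem}\label{lem:reduction}
Let $p\geq1$, let $\rho$ be a $p$-gauge, and let $\psi_G$ and $\psi_H$ be $\rho$-embeddings of $G$ and $H$ into $L_p$. Suppose that $\Phi\colon\Gamma\to L_p$ is Lipschitz and that
\[
\norm{\Phi(u)-\Phi(v)}_p\geq\theta_\kappa\big(\rho(\tsp(x,S,x))\big)
\]
for all $u,v\in\Gamma$. Then $\Gamma$ has a $(\theta_\kappa\circ\rho)$-embedding into $L_p$, which is equivariant if $\psi_G$, $\psi_H$ and $\Phi$ are.
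\end{lem}

\begin{proof}
After a translation, $\psi_G(e)=0$. Define $\Psi\colon\Gamma\to L_p\oplus_pL_p\oplus_p\ell_p(H;L_p)$ by
\[
\Psi(f,x)=\Big(\Phi(f,x),\ \psi_H(x),\ \big(\psi_G(f(z))\big)_{z\in H}\Big).
\]
Adjacent elements have images a bounded distance apart, so $\Psi$ is Lipschitz. Put
\[
t_1=\tsp(x,S,x),\qquad t_2=d_H(x,y),\qquad t_3=\sum_{z\in S}d_G(f(z),g(z)).
\]
The three components of $\Psi(u)-\Psi(v)$ have norms at least $\theta_\kappa(\rho(t_1))$, $\rho(t_2)$ and $\rho(t_3)$, the last by subadditivity of $\rho^p$. By \eqref{eq:distance} we have $d_\Gamma(u,v)\leq t_1+t_2+t_3$, so subadditivity gives an $i$ with $\rho(t_i)\geq\rho(d_\Gamma(u,v))/3$. Hence $3\Psi$ is a $(\theta_\kappa\circ\rho)$-embedding.

In the equivariant case, $\Gamma$ acts on the second summand through $H$. On the third, $(g,h)$ acts by $(\eta_z)_z\mapsto(g(z)\cdot\eta_{h^{-1}z})_z$, and the third component of $\Psi$ is the orbit map of $0$.
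\end{proof}

Given $\psi\colon H\to L_p$, we write $\delta(a,b)=\norm{\psi(a)-\psi(b)}_p$, and we call a subset of $H$ \emph{$R$-separated} if $\delta(a,b)\geq R$ for any two of its distinct points. The next lemma is the usual comparison of a tour with a hierarchy of nets.

\begin{lem}\label{lem:nets}
Let $p\in[1,2]$, let $\rho$ be a $p$-gauge and let $\psi\colon H\to L_p$ be a $\rho$-embedding. For every $x\in H$ and every finite $S\subset H$ there are sets $A_j\subset S\setminus\{x\}$, $j\geq0$, all but finitely many of them empty, such that $A_j\cup\{x\}$ is $2^j$-separated and
\[
\rho\big(\tsp(x,S,x)\big)^p\leq8\sum_{j\geq0}2^{jp}\abs{A_j}.
\]
\end{lem}

\begin{proof}
Let $A_0=S\setminus\{x\}$. Since $\rho(1)=1$, the set $A_0\cup\{x\}$ is $1$-separated. Given $A_j$, let $A_{j+1}$ be a maximal subset of $A_j$ for which $A_{j+1}\cup\{x\}$ is $2^{j+1}$-separated. These sets are eventually empty. By maximality, each $a\in A_j\setminus A_{j+1}$ has a parent $a'\in A_{j+1}\cup\{x\}$ with $\delta(a,a')<2^{j+1}$. The edges $aa'$ form a tree on $S\cup\{x\}$, and walking around this tree shows that $\tsp(x,S,x)\leq2\sum_{a\in A_0}d_H(a,a')$. Therefore
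\[
\rho\big(\tsp(x,S,x)\big)^p\leq2\sum_{a\in A_0}\rho\big(d_H(a,a')\big)^p\leq2\sum_{a\in A_0}\delta(a,a')^p\leq2\sum_{j\geq0}2^{(j+1)p}\abs{A_j}.\qedhere
\]
\end{proof}

\section{A lifting lemma for random cells}\label{sec:lifting}

Let $\Omega$ be the set of non-constant functions $\phi\colon H\to[0,1]$, with the Borel structure inherited from $[0,1]^H$. The \emph{cell} of $\phi$ is its zero set $Z(\phi)$. For $x\in H$ and a finite set $S\subset H$, put
\[
\Omega(x,S)=\{\phi\in\Omega:\ \phi(x)=1\text{ and }Z(\phi)\cap S\neq\emptyset\}.
\]
A Borel measure $\mu$ on $\Omega$ is \emph{$p$-admissible} if
\[
\int_\Omega\abs{\phi(x)-\phi(y)}^p\,d\mu(\phi)\leq1\qquad\text{for all adjacent }x,y\in H.
\]
Such a measure is $\sigma$-finite. Indeed, the countably many sets $\{\phi:\abs{\phi(x)-\phi(y)}>1/n\}$, with $x,y$ adjacent, have finite measure and cover $\Omega$.

\begin{lem}\label{lem:lifting}
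Let $p\geq1$ and let $\mu$ be $p$-admissible. There is a $1$-Lipschitz map $\Phi\colon\Gamma\to L_p$ such that
\[
\norm{\Phi(u)-\Phi(v)}_p^p\geq\mu\big(\Omega(x,S)\big)\qquad\text{for all }u,v\in\Gamma.
\]
If $\mu$ is $H$-invariant, then $\Phi$ is equivariant.
\end{lem}

\begin{proof}
For $f\in G^{(H)}$ and $Z\subset H$, let $f|_Z\in G^{(H)}$ be equal to $f$ on $Z$ and to $e$ elsewhere. Equip the Borel set
\[
W=\{(\phi,\xi)\in\Omega\times G^{(H)}:\ \supp\xi\subset Z(\phi)\}
\]
with the product of $\mu$ and the counting measure. For $u=(f,x)$ define $F_u\colon W\to[0,1]$ by
\[
F_u(\phi,\xi)=\begin{cases}\phi(x)&\text{if }\xi=f|_{Z(\phi)},\\0&\text{otherwise.}\end{cases}
\]
We have $f|_{Z(\phi)}=g|_{Z(\phi)}$ exactly when $Z(\phi)$ misses $S$. Thus, for each $\phi$,
\begin{equation}\label{eq:fibre}
\sum_\xi\abs{F_u(\phi,\xi)-F_v(\phi,\xi)}^p=
\begin{cases}
\abs{\phi(x)-\phi(y)}^p&\text{if }Z(\phi)\cap S=\emptyset,\\
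\phi(x)^p+\phi(y)^p&\text{if }Z(\phi)\cap S\neq\emptyset.
\end{cases}
\end{equation}
Suppose that $u$ and $v$ are adjacent. If $S=\emptyset$ and $x,y$ are adjacent, then \eqref{eq:fibre} and admissibility give $\norm{F_u-F_v}_p\leq1$. Otherwise $x=y$ and $S=\{x\}$, and then \eqref{eq:fibre} vanishes in both of its cases, the second because $\phi(x)=0$ there. It follows that $\Phi(u)=F_u-F_e$ belongs to $L_p(W)$ and that $\Phi$ is $1$-Lipschitz. For arbitrary $u,v$, the right-hand side of \eqref{eq:fibre} is at least $1$ on $\Omega(x,S)$, which gives the lower bound.

Now assume that $\mu$ is invariant. We have $Z(h\phi)=hZ(\phi)$, and $f\mapsto f|_Z$ is a homomorphism. Hence
\[
(g,h)\cdot(\phi,\xi)=\big(h\phi,\ (g\cdot h\xi)|_{hZ(\phi)}\big)
\]
defines an action of $\Gamma$ on $W$. The element $(g,h)$ maps the fibre over $\phi$ bijectively onto the fibre over $h\phi$, so the action preserves the measure. For $\gamma=(g,h)$ we have $\gamma u=(g\cdot hf,hx)$ and $(h\phi)(hx)=\phi(x)$. Also, $(g\cdot h\xi)|_{hZ(\phi)}=(g\cdot hf)|_{hZ(\phi)}$ if and only if $\xi=f|_{Z(\phi)}$. Therefore $F_{\gamma u}(\gamma w)=F_u(w)$ for all $w\in W$. If $\pi$ denotes the induced isometric representation on $L_p(W)$, this gives $\Phi(\gamma u)=\pi(\gamma)\Phi(u)+\Phi(\gamma)$.
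\end{proof}

\begin{rem}
Suppose that the base is mapped into a random dominating tree with expected expansion at most $D$. For each edge of weight $w$, put mass $w/(2D)$ on the indicator function of each of its two sides, and average over the tree. The resulting measure is $1$-admissible, and $2D\mu(\Omega(x,S))$ is the expected weight of the subtree spanned by $S\cup\{x\}$, which is at least $\frac12\tsp(x,S,x)$. Up to constants, this is the situation of \cite{BMSZ20}.
\end{rem}

In the following definition, domination is required only for sets of limited size.

\begin{defn}
An injective map $\psi\colon H\to L_p$ admits a \emph{stochastic approximation of order $\beta>0$} if there are $c>0$ and $p$-admissible measures $\mu_{j,m}$, indexed by the integers $m\geq1$ and $0\leq j\leq m$, such that
\begin{equation}\label{eq:approx}
\mu_{j,m}\big(\Omega(x,A)\big)\geq\frac{c\,2^{jp}\abs A}{m^\beta}
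\end{equation}
whenever $x\notin A$, $\abs A\leq2^m$ and $A\cup\{x\}$ is $2^j$-separated. The approximation is \emph{invariant} if every $\mu_{j,m}$ is $H$-invariant.
\end{defn}

We glue these measures along a doubly exponential sequence of sizes, as is done for embeddings in \cite[Section 5]{BMSZ20}.

\begin{prop}\label{prop:gluing}
Let $p\in[1,2]$, let $\rho$ be a $p$-gauge, and let $\psi_G$ and $\psi_H$ be $\rho$-embeddings of $G$ and $H$ into $L_p$. If $\psi_H$ admits a stochastic approximation of order $\beta$ and $(\beta+1)/p<\kappa\leq4$, then $G\wr H$ has a $(\theta_\kappa\circ\rho)$-embedding into $L_p$. It is equivariant if $\psi_G$ and $\psi_H$ are equivariant and the approximation is invariant.
\end{prop}

\begin{proof}
Since $\kappa p-\beta>1$, there is $c_0>0$ for which the measure
\[
\mu=c_0\sum_{m\in\{1,2,4,8,\dots\}}m^{\beta-\kappa p}\sum_{j=0}^m\mu_{j,m}
\]
is $p$-admissible. Let $\Phi$ be the map given by Lemma \ref{lem:lifting}. Fix $u,v\in\Gamma$, take the sets $A_j$ of Lemma \ref{lem:nets}, and put $M=\sum_j2^{jp}\abs{A_j}$. If $M=0$, then $\tsp(x,S,x)=0$. Otherwise, let $m\in\{1,2,4,\dots\}$ be minimal with $M\leq2^m$. Then $m\leq6\log(60+M^{1/p})$. Moreover $\abs{A_j}\leq2^m$ for all $j$, and $A_j=\emptyset$ for $j>m$. As $\Omega(x,A_j)\subset\Omega(x,S)$, inequality \eqref{eq:approx} yields
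\[
\norm{\Phi(u)-\Phi(v)}_p^p\geq c_0\,m^{\beta-\kappa p}\sum_{j=0}^m\mu_{j,m}\big(\Omega(x,A_j)\big)\geq\frac{c_0\,c\,M}{m^{\kappa p}}.
\]
By Lemma \ref{lem:nets} we have $M^{1/p}\geq\rho(\tsp(x,S,x))/8$, and so
\[
\norm{\Phi(u)-\Phi(v)}_p\gtrsim\theta_\kappa(M^{1/p})\geq\tfrac18\,\theta_\kappa\big(\rho(\tsp(x,S,x))\big).
\]
It remains to apply Lemma \ref{lem:reduction} to a multiple of $\Phi$.
\end{proof}

\section{Stochastic approximation of subsets of $L_p$}\label{sec:cells}

In this section $p\in[1,2]$, and $\psi\colon H\to L_p$ is an injective $L$-Lipschitz map, with $L\geq1$. We show that $\psi$ always admits a stochastic approximation. Let $\bT=\bR/\bZ$, and for $t\in\bT$ let $\abs t\in[0,1/2]$ be its distance to $0$. We will use the classical fact that $\eta\mapsto\exp(-\norm\eta_p^p)$ is positive definite on $L_p$ for $p\leq2$ (see \cite[Chapter 8]{BL00}). The first step is to map $H$ randomly into the circle.

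\begin{lem}\label{lem:circle}
For every $R\geq1$ there is a random element $(Y_z)_{z\in H}$ of $\bT^H$ such that the following hold for all distinct $a,b\in H$.
\begin{enumerate}
\item[(i)] $Y_a$ is uniformly distributed and independent of $Y_b-Y_a$.
\item[(ii)] If $a$ and $b$ are adjacent, then $\bE\abs{Y_b-Y_a}^p\leq L^pR^{-p}(1+8\log R)$.
\item[(iii)] If $\delta(a,b)\geq R$, then $\bE\abs{Y_b-Y_a}\geq1/10$.
\end{enumerate}
If $\psi$ is equivariant, then the law of $Y$ is $H$-invariant.
\end{lem}

\begin{proof}
On the discrete abelian group $\bZ^{(H)}$, consider the function
\[
\Lambda(n)=\1_{\{\sum_zn_z=0\}}\cdot\exp\Big(-R^{-p}\Big\|\sum_zn_z\psi(z)\Big\|_p^p\Big).
\]
It is the product of two positive definite functions, and $\Lambda(0)=1$. By Bochner's theorem there is a unique law on $\bT^H$ for which $\bE\exp(2\pi i\sum_zn_zY_z)=\Lambda(n)$ for all $n$. An affine isometry preserves the norm of a linear combination whose coefficients add up to zero. So if $\psi$ is equivariant, then $\Lambda$ is $H$-invariant, and so is the law of $Y$.

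Put $\Delta=Y_b-Y_a$ and $\e=\delta(a,b)/R$. For $k,l\in\bZ$ we have
\begin{equation}\label{eq:fourier}
\bE\exp\big(2\pi i(kY_a+l\Delta)\big)=\1_{\{k=0\}}\exp(-\abs l^p\e^p).
\end{equation}
This proves (i). It also shows that $\Delta$ has the law of $\e\zeta/(2\pi)$ modulo $1$, where $\zeta$ is a real random variable with characteristic function $\exp(-\abs t^p)$. By the truncation inequality for characteristic functions, for $r>0$,
\[
\bP(\abs\zeta\geq2/r)\leq\frac1r\int_{-r}^r\big(1-\exp(-\abs t^p)\big)\,dt\leq r^p.
\]
Hence $\bP(\abs\zeta^p\geq s)\leq4/s$ for all $s>0$. If $a$ and $b$ are adjacent, then $\e\leq L/R$, and therefore
\[
\bE\abs\Delta^p\leq\frac{L^p}{R^p}\,\bE\min\{R^p,\abs\zeta^p\}\leq\frac{L^p}{R^p}\Big(1+\int_1^{R^p}\frac4s\,ds\Big)\leq\frac{L^p}{R^p}(1+8\log R).
\]
This is (ii). Finally, $2\pi\abs t\geq1-\cos(2\pi t)$ on $\bT$. If $\e\geq1$, then \eqref{eq:fourier} gives $\bE\abs\Delta\geq(1-\exp(-1))/(2\pi)>1/10$.
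\end{proof}

Our cells are the preimages of a box under $k$ independent copies of $Y$. A cell contains a given point with the exponentially small probability $2^{-k}$, and we compensate for this by giving the measure a weight of order $2^k$. The point of the next proof is that the cost of the boundary is also of order $2^{-k}$, up to polynomial factors, provided that the soft margin of the box has width of order $1/k$.

\begin{lem}\label{lem:cells}
The map $\psi$ admits a stochastic approximation of order $2p$, which is invariant if $\psi$ is equivariant.
\end{lem}

\begin{proof}
Fix $m\geq1$ and $0\leq j\leq m$. Put $R=2^j$ and $k=7(m+1)$. Since $(9/10)^7<1/2$, we have
\begin{equation}\label{eq:k}
2^m(9/10)^k\leq1/2.
\end{equation}
Consider the arcs $I=\{t\in\bT:\abs t\leq\frac14\}$ and $J=\{t\in\bT:\abs t<\frac14+\frac1{40k}\}$. Let $\chi\colon\bT\to[0,1]$ be the continuous function that is $1$ on $I$, is $0$ outside $J$, and is affine on the two remaining arcs. Let $Y^1,\dots,Y^k$ be independent copies of the random element $Y$ of Lemma \ref{lem:circle}, and define
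\[
\phi(z)=1-\prod_{i=1}^k\chi(Y_z^i),\qquad z\in H.
\]
Thus $\phi(z)=0$ if and only if all the $Y^i_z$ lie in $I$, and $\phi(z)<1$ if and only if they all lie in $J$.

We first estimate the variation of $\phi$ between adjacent points $x$ and $y$. For every $s\in\bT$, Jensen's inequality gives
\[
\int_\bT\abs{\chi(t+s)-\chi(t)}^p\,dt\leq\abs s^p\int_\bT\abs{\chi'(t)}^p\,dt=2(40k)^{p-1}\abs s^p\leq80k^{p-1}\abs s^p.
\]
By parts (i) and (ii) of Lemma \ref{lem:circle}, it follows that
\[
\bE\abs{\chi(Y_y)-\chi(Y_x)}^p\leq80k^{p-1}L^pR^{-p}(1+8\log R).
\]
Now write
\[
\phi(x)-\phi(y)=\sum_{i=1}^k\big(\chi(Y^i_y)-\chi(Y^i_x)\big)\prod_{l<i}\chi(Y^l_x)\prod_{l>i}\chi(Y^l_y).
\]
In each summand the $k$ factors are independent. Each factor other than the difference has $p$-th moment at most $\frac12+\frac1{20k}$, the length of $J$, and $(\frac12+\frac1{20k})^{k-1}\leq3\cdot2^{-k}$. Minkowski's inequality now gives
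\begin{equation}\label{eq:boundary}
\bE\abs{\phi(x)-\phi(y)}^p\leq240\,k^{2p-1}2^{-k}L^pR^{-p}(1+8\log R)\leq K\,2^{-k}2^{-jp}m^{2p},
\end{equation}
where $K$ depends only on $L$. In the last step we used $k\leq14m$ and $1+8\log R\leq7m$.

Next we show that a cell tends to pick out single points of a separated set. Suppose that $\delta(a,b)\geq R$. The half-circle $I$ meets its translate by $s$ in a set of measure $\frac12-\abs s$. By parts (i) and (iii) of Lemma \ref{lem:circle},
\[
\bP(Y_a\in I,\ Y_b\in J)\leq\frac12-\bE\abs{Y_b-Y_a}+\bP(Y_b\in J\setminus I)\leq\frac12-\frac1{10}+\frac1{20}=\frac12\cdot\frac9{10}.
\]
Consequently $\bP(\phi(a)=0,\ \phi(b)<1)\leq2^{-k}(9/10)^k$, whereas $\bP(\phi(a)=0)=2^{-k}$.

Let $x\notin A$, $\abs A\leq2^m$, and let $A\cup\{x\}$ be $R$-separated. For $a\in A$, let $E_a$ be the event that $\phi(a)=0$ and that $\phi=1$ at each of the $\abs A$ other points of $A\cup\{x\}$. By a union bound and \eqref{eq:k},
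\[
\bP(E_a)\geq2^{-k}\big(1-\abs A(9/10)^k\big)\geq2^{-k-1}.
\]
The events $E_a$ are disjoint, and each of them implies that $\phi\in\Omega(x,A)$. Hence
\begin{equation}\label{eq:capture}
\bP\big(\phi\in\Omega(x,A)\big)\geq2^{-k-1}\abs A.
\end{equation}

Let $\mu_{j,m}$ be the law of $\phi$, restricted to $\Omega$ and multiplied by $2^k2^{jp}/(Km^{2p})$. It is $p$-admissible by \eqref{eq:boundary}, and by \eqref{eq:capture} it satisfies \eqref{eq:approx} with $\beta=2p$ and $c=1/(2K)$. It is invariant whenever the law of $Y$ is.
\end{proof}

Since $(2p+1)/p\leq3$, Proposition \ref{prop:gluing} and Lemma \ref{lem:cells} together prove our embedding theorem.

\begin{thm}\label{thm:main}
Let $p\in[1,2]$ and let $\rho$ be a $p$-gauge. If the finitely generated groups $G$ and $H$ have $\rho$-embeddings into $L_p$, then there is a Lipschitz map $\Psi\colon G\wr H\to L_p$ such that
\[
\norm{\Psi(u)-\Psi(v)}_p\geq\frac{\rho(t)}{\log^4(60+\rho(t))},\qquad t=d_{G\wr H}(u,v),
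\]
for all $u,v\in G\wr H$. If the embeddings of $G$ and $H$ are equivariant, then $\Psi$ can be taken to be equivariant.
\end{thm}

The loss is logarithmic in $\rho(t)$ rather than in $t$, so the theorem has content even for very slowly growing gauges. Apart from equivariance, the proof uses only that $G$ and $H$ are countable connected graphs, with a base point $e$ in $G$.

\section{Applications and limitations}\label{sec:app}

To turn Theorem \ref{thm:main} into a formula we need matching upper bounds. These come from known arguments. The first is the skew cube argument of \cite{AGS06}.

\begin{lem}\label{lem:cubes}
Let $\Gamma$ be a finitely generated group, let $C>0$, and let $(N_n)_{n\geq1}$ be positive integers with $\limsup_n\log N_n/\log n=\infty$. Suppose that for every $n$ there is a map $\{0,1\}^{N_n}\to\Gamma$ that sends adjacent vertices to points at distance at most $Cn$, and antipodal vertices to points at distance at least $N_n/C$. Then $\alpha_p^*(\Gamma)\leq\max\{1/p,1/2\}$ for every $p\in[1,\infty)$.
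\end{lem}

\begin{proof}
The space $L_p$ has Enflo type $q=\min\{p,2\}$ (see for instance \cite{IVV20}). This means that for any map from $\{0,1\}^N$ into $L_p$, the mean $q$-th power of the length of a diagonal is at most $C_pN$ times the mean $q$-th power of the length of an edge. If $\Gamma$ has a $t^\alpha$-embedding into $L_p$, it follows that $N_n^{\alpha q}\lesssim N_nn^q$ for all $n$. Hence $\alpha\leq1/q$.
\end{proof}

\begin{prop}\label{prop:upper}
If $G$ is non-trivial and $H$ is not virtually cyclic, then $\alpha_p^*(G\wr H)\leq\max\{1/p,1/2\}$ for every $p\in[1,\infty)$.
\end{prop}

\begin{proof}
By \eqref{eq:distance}, the configurations with values in a fixed pair $\{e,s\}$ of adjacent elements of $G$ form an isometric copy of $\bZ_2\wr H$. So we may assume that $G=\bZ_2$. Let $B_n$ be the ball of radius $n$ about $e$ in $H$. If $H$ does not have polynomial growth, apply Lemma \ref{lem:cubes} to the cubes $\{(f,e):\supp f\subset B_n\}$. Their edges have length at most $2n+1$ and their diagonals have length at least $\abs{B_n}$.

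If $H$ has polynomial growth, then $\abs{B_n}\asymp n^D$ for an integer $D$ by the theorems of Gromov \cite{Gro81} and Bass \cite{Bass72}, and $D\geq2$ because $H$ is not virtually cyclic. For such groups Naor and Peres \cite[Equation (1)]{NP11} proved that $\alpha_p^*(\bZ_2\wr H)=\max\{1/p,1/2\}$.
\end{proof}

\begin{thm}\label{thm:formula}
Let $G$ and $H$ be finitely generated groups, and let $\alpha_p$ denote either $\alpha_p^*$ or $\alpha_p^\#$. Then
\[
\alpha_1(G\wr H)=\min\{\alpha_1(G),\alpha_1(H)\}.
\]
If $G$ is non-trivial and $H$ is not virtually cyclic, then for every $p\in[1,2]$
\[
\alpha_p(G\wr H)=\min\Big\{\alpha_p(G),\alpha_p(H),\frac1p\Big\}.
\]
\end{thm}

\begin{proof}
Let $p\in[1,2]$ and $0<\alpha<\min\{\alpha_p(G),\alpha_p(H),1/p\}$. Theorem \ref{thm:main} with $\rho(t)=t^\alpha$ gives $\alpha_p(G\wr H)\geq\alpha$. This proves both lower bounds. Conversely, $G$ and $H$ are isometrically embedded subgroups of $G\wr H$, so $\alpha_p(G\wr H)\leq\min\{\alpha_p(G),\alpha_p(H)\}$. The bound $1/p$ follows from Proposition \ref{prop:upper} and the inequality $\alpha_p^\#\leq\alpha_p^*$.
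\end{proof}

For the examples we use the standard inequality
\begin{equation}\label{eq:snowflake}
\alpha_p^*(\Gamma)\geq\max\{1/p,1/2\}\cdot\alpha_1^*(\Gamma),\qquad 1\leq p<\infty.
\end{equation}
It holds because $(L_1,\norm{\cdot}_1^{1/p})$ and $L_2$ both embed isometrically into $L_p$ (see \cite[Proof of Theorem 1.1]{Li10}). Combined with Theorem \ref{thm:formula} and Proposition \ref{prop:upper}, it gives the following.

\begin{cor}\label{cor:one}
The class of finitely generated groups with $\alpha_1^*=1$ is closed under wreath products. If $G$ and $H$ belong to this class, $G$ is non-trivial and $H$ is not virtually cyclic, then $\alpha_p^*(G\wr H)=\max\{1/p,1/2\}$ for every $p\in[1,\infty)$.
\end{cor}

This class contains all polycyclic groups and all hyperbolic groups, whose Hilbert compression exponent is already $1$ (see \cite{Tes11}). Starting from cyclic groups, we obtain the answers to the questions of Arzhantseva, Guba and Sapir and of Li.

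\begin{cor}\label{cor:iterated}
Every iterated wreath product of cyclic groups, with any bracketing, has $L_1$-compression exponent $1$. In particular $\alpha_1^*(W_k)=1$ for all $k$. For $k\geq2$ and $p\in[1,\infty)$ we have $\alpha_p^*(W_k)=\max\{1/p,1/2\}$, and
\[
\alpha_2^*\big(\bZ\wr(\bZ\wr\bZ)\big)=\alpha_2^*\big(\bZ_2\wr(\bZ_2\wr\bZ)\big)=\frac12.
\]
\end{cor}

Let $S_{r,d}$ be the free solvable group of rank $r$ and derived length $d$. For $d\geq2$, the Magnus embedding is an injective homomorphism $\iota\colon S_{r,d}\to\bZ^r\wr S_{r,d-1}$ whose second coordinate is the quotient map $S_{r,d}\to S_{r,d-1}$. Sale \cite[Theorem 1]{Sale15} proved that $\iota$ is bi-Lipschitz. We can now answer his question.

\begin{cor}\label{cor:solvable}
For $r\geq2$, $d\geq3$ and $p\in[1,\infty)$ we have $\alpha_p^*(S_{r,d})=\max\{1/p,1/2\}$.
\end{cor}

\begin{proof}
We have $S_{r,1}=\bZ^r$, so Sale's theorem, Corollary \ref{cor:one} and induction give $\alpha_1^*(S_{r,d})=1$ for every $d$. The lower bound then follows from \eqref{eq:snowflake}.

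For the upper bound put $H=S_{r,d-1}$. This group has exponential growth, since it maps onto $\bZ\wr\bZ$. Choose $w\neq e$ in the kernel of $S_{r,d}\to H$. Then $\iota(w)=(f,e)$, where $E=\supp f$ is finite and non-empty. For $x$ in the ball $B_n$ of $H$, let $w_x$ be the conjugate of $w$ by a lift of $x$ of length at most $n$. Then $w_x$ has length at most $2n+d(e,w)$. Since $\bZ^r$ is abelian, $\iota(w_x)=(xf,e)$, and the elements $w_x$ commute.

Let $P$ be a maximal subset of $B_n$ for which the sets $xE$, $x\in P$, are pairwise disjoint. Then $B_n\subset PEE^{-1}$, so $\abs P\geq\abs{B_n}/\abs E^2$. Consider the map $\e\mapsto\prod_{x\in P}w_x^{\e_x}$ on $\{0,1\}^P$. Its edges have length $O(n)$. After applying $\iota$, antipodal vertices differ in at least $\abs P$ lamps, so the diagonals have length $\gtrsim\abs P$. Lemma \ref{lem:cubes} completes the proof.
\end{proof}

We turn to the limitations. For $p>1$ the hypothesis on $H$ in Theorem \ref{thm:formula} cannot be dropped, because $\alpha_2^*(\bZ\wr\bZ)=2/3$. Over the base $\bZ$ the equivariant exponents obey a different formula, proved in \cite{BZ21}. Some loss in Theorem \ref{thm:main} is also unavoidable. Both $\bZ_2$ and $\bZ^2$ embed isometrically into $L_1$, but Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald \cite{ACCNNW26} have shown that $\bZ_2\wr\bZ^2$ has no bi-Lipschitz embedding into $L_1$. We make no claim that our power of the logarithm is optimal.

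Finally, for $p>2$ the function $\exp(-\norm\cdot_p^p)$ is not positive definite, and the proof of Lemma \ref{lem:circle} breaks down. For $G$ non-trivial and $H$ not virtually cyclic, we obtain in this range only
\[
\min\{\alpha_2^*(G),\alpha_2^*(H),\tfrac12\}\leq\alpha_p^*(G\wr H)\leq\min\{\alpha_p^*(G),\alpha_p^*(H),\tfrac12\}.
\]
The two sides agree in all the examples above. They do not settle Li's further question \cite[Remark 1.2]{Li10} of whether wreath products preserve positivity of $\alpha_p^*$ for $p>2$.

\section{A remark on random trees}\label{sec:trees}

When $p=1$ the soft boundaries are unnecessary, and the cells can be taken to be the nodes of a random tree. This brings the argument closer to \cite{BMSZ20} and reduces the loss.

\begin{lem}\label{lem:trees}
Every injective Lipschitz map $\psi\colon H\to L_1$ admits a stochastic approximation of order $1$.
\end{lem}

\begin{proof}
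Let $\psi$ be $L$-Lipschitz with values in $L_1[0,1]$, and fix a Borel representative of each $\psi(z)$. A point $(s,t)\in[0,1]\times\bR$ cuts $H$ into the set $\{z:\psi(z)(s)>t\}$ and its complement. The points whose cut separates $a$ from $b$ form a set of area $\delta(a,b)$. Take a Poisson process of unit intensity on $[0,1]\times\bR\times(0,\infty)$. Let $\Pi_\lambda$ be the partition of $H$ generated by the cuts of those points of the process whose last coordinate is at most $\lambda$. These partitions are nested, so along any increasing sequence of values of $\lambda$ they are the levels of a random tree. Two points $a,b$ lie in the same part of $\Pi_\lambda$ with probability $\exp(-\lambda\delta(a,b))$.

Given $j$ and $m$, put $\lambda=(m+1)2^{-j}$, and for Borel sets $U\subset\Omega$ define
\[
\mu_{j,m}(U)=\frac1{2L\lambda}\,\bE\,\big|\{C\in\Pi_\lambda:\ \1_{H\setminus C}\in U\}\big|.
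\]
Adjacent points lie in different parts with probability at most $L\lambda$, and in that case exactly two parts distinguish them. Hence $\mu_{j,m}$ is $1$-admissible. Now let $x\notin A$, $\abs A\leq2^m$, and let $A\cup\{x\}$ be $2^j$-separated. A given $a\in A$ shares its part with another point of $A\cup\{x\}$ with probability at most $2^m\exp(-m-1)\leq1/2$. So the expected number of parts that meet $A$ and miss $x$ is at least $\abs A/2$, and
\[
\mu_{j,m}\big(\Omega(x,A)\big)\geq\frac{\abs A}{4L\lambda}\geq\frac{2^j\abs A}{8Lm}.\qedhere
\]
\end{proof}

Proposition \ref{prop:gluing} now applies with any $\kappa\in(2,4]$. For the gauge $\rho(t)=t$ it gives the following.

\begin{cor}\label{cor:L1}
If $G$ and $H$ admit bi-Lipschitz embeddings into $L_1$, then for every $\e>0$ there is a map $\Psi\colon G\wr H\to L_1$ such that, for all $u,v\in G\wr H$,
\[
\frac{d_{G\wr H}(u,v)}{\log^{2+\e}\big(2+d_{G\wr H}(u,v)\big)}\lesssim\norm{\Psi(u)-\Psi(v)}_1\leq d_{G\wr H}(u,v).
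\]
\end{cor}

Since $\bZ\wr\bZ$ admits a bi-Lipschitz embedding into $L_1$ \cite{NP08}, this applies in particular to $\bZ\wr(\bZ\wr\bZ)$.

\end{document}
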